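\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Projective duality for Laplacians, and isospectral metrics
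with simple length spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension $n\geq6$ we construct two isospectral Riemannian metrics
on $T^{n-3}\times\R\PP^3$ which are not locally isometric, although all their
closed geodesics are nondegenerate and the primitive lengths are rationally
independent. This answers in the negative Zelditch's question whether a metric
with simple length spectrum is determined by its Laplace spectrum. We start
from Faifman's observation that projective duality intertwines all
Hamiltonians that factor through the momentum map of the general linear group.
We quantize this duality, and find an infinite-dimensional family of metrics
for which the quantized Hamiltonian is the Laplace--Beltrami operator, up to a
constant. A transversality argument inside the family then separates the
closed geodesics.
\end{abstract}

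Two closed Riemannian manifolds are \emph{isospectral} if their Laplacians on
functions have the same eigenvalues, counted with multiplicity. For a survey of
what the eigenvalues reveal, see \cite{Ze3}.

The main device for reading geometry off the spectrum is the trace formula of
\cite{CV,DG}. It is most effective under two assumptions. The first is that the
metric is \emph{bumpy}: all closed geodesics, iterates included, are
nondegenerate. The second is that the length spectrum is \emph{simple}: no two
closed geodesics have the same length, up to the choice of orientation and base
point. Both assumptions hold for a generic metric \cite{Ab,An,DG}. Under them,
each closed geodesic produces its own singularity of the wave trace. The
spectrum then determines all the lengths and, in the absence of resonances,
the Birkhoff normal forms \cite{Gu,Ze2}. Without simplicity the contributions
of different orbits may interfere; see \cite{St2}, and \cite{KV} for billiards.

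The standard isospectral pairs are of a different nature. In Sunada's
construction \cite{Su} the two manifolds cover a common base, and a closed
geodesic of the base usually has several lifts, with commensurable lengths.
The locally non-isometric examples of Gordon, Szab\'o and Schueth
\cite{Go1,Go2,Sz,Sc} carry isometric torus actions, which move closed geodesics
in families. Sutton's examples \cite{St1} are homogeneous. In 1992 Zelditch
\cite{Ze1} asked whether every metric with simple length spectrum is
determined by its Laplace spectrum. He obtained positive results for negatively
curved surfaces, assuming that the Laplacians are intertwined by a Fourier
integral operator. We show that in general the answer is no.

\begin{thm*}
For every $n\geq6$ there are smooth Riemannian metrics $g_+$ and $g_-$ on
$T^{n-3}\times\R\PP^3$ with the following properties.
\begin{enumerate}
\item They are isospectral.
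\item Each of them is bumpy, and the lengths of its primitive unoriented closed
geodesics are linearly independent over $\Q$. In particular, its length
spectrum is simple.
\item Their scalar curvatures have different minima. In particular, they are
not locally isometric, and have no common Riemannian cover.
\end{enumerate}
\end{thm*}

We know of no earlier pair of non-isometric isospectral manifolds with simple
length spectrum. Our construction comes from Finsler geometry. A norm on
$\Hom(V,V)$ induces a quotient Finsler metric on every oriented Grassmannian
$\tilde G(V,k)$ of a real vector space $V$. Extending the approach of
\'Alvarez Paiva \cite{AP} to Sch\"affer's dual girth conjecture, Faifman
\cite{Fa} proved the following.

\begin{thm*}[Faifman]
For a smooth strictly convex norm on $\Hom(V,V)$, the quotient metrics on
$\tilde G(V,k)$ and $\tilde G(V,\dim V-k)$ have the same Holmes--Thompson
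volume and the same length spectrum.
\end{thm*}

The reason is that a covector on either Grassmannian is a nilpotent operator
$T$, and the map $(\operatorname{Im}T,T)\mapsto(\operatorname{Ker}T,T)$ is a
symplectomorphism between dense open sets that commutes with the momentum maps
of $GL(V)$. It therefore preserves every function of $T$. What matters for us
is that $GL(V)$ is not compact. It need not act by isometries, so the
Hamiltonians to which the argument applies need not have any symmetry.

We use the case $k=1$, $\dim V=4$, fibrewise over a torus. The duality has a
unitary counterpart, which intertwines the operators built from the action of
$GL(V)$ on half-densities. In general such an operator differs from the
Laplacian of its symbol by a potential, and this is the first obstacle. We
exhibit a family in which the potential is constant.

\begin{thm*}
For $d\geq3$, every smooth map $c$ from $T^d$ to the positive definite
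$3\times3$ matrices of determinant one gives rise to a pair of isospectral
metrics $g_\pm$ on $T^d\times\R\PP^3$. Their geodesic flows are symplectically
conjugate on an invariant dense open set containing all the closed orbits.
\end{thm*}

The second obstacle is that the bumpy metric theorem does not apply to such a
thin family: we may vary the metric only as a function of the point of the
torus. We overcome this by showing that, for generic $c$, a geodesic which is
not horizontal is determined by any small piece of its projection to the
torus. The horizontal geodesics, at which the duality is undefined, are
arranged never to close.

We do not know whether such pairs exist in dimensions below six. Our family has
infinite codimension among all metrics, so the result says nothing against the
spectral determination of a generic metric.

\subsection*{Attribution}

The use of the momentum map to identify two dual geodesic flows is taken from
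\cite{Fa}. The unitary operator in Lemma \ref{lem:duality} is classical: it is
the Fourier transform of homogeneous functions, an instance of the intertwining
operators of Knapp and Stein \cite{KS}. Subsection \ref{sub:bumpy} follows the
usual scheme for bumpy metric theorems \cite{Ab,An,Wh}. Proposition
\ref{prop:observe} is in the spirit of the generic observability theorems of
control theory \cite{GK}, but does not rely on them.

\section{Background from symplectic and spectral geometry}

\subsection{Closed geodesics and their variations}

Let $(M,g)$ be a closed Riemannian manifold. We write $g^{-1}$ for the
cometric, $H=\frac12g^{-1}(\xi,\xi)$ for the geodesic Hamiltonian, and
$\omega$ for the symplectic form on $T^*M$. Geodesics have unit speed, and are
identified with their lifts to $\{H=\frac12\}$. A vector field $Y$ defines the
function $h_Y(\xi)=\xi(Y)$, which evolves by
\begin{equation}\label{eq:momentum}
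\frac{d}{dt}h_Y=-\frac12(\Lie_Yg^{-1})(\xi,\xi).
\end{equation}
By a \emph{Jacobi field} we mean a solution $\zeta(t)$ of the linearized flow
that is tangent to the energy level. It is \emph{trivial} if it is a multiple
of the Hamiltonian vector field.

Let $\gamma$ be a closed geodesic of length $L$, and let $\Sigma\subset M$ be a
small hypersurface transverse to it at $\gamma(0)$. The unit covectors over
$\Sigma$ that are close to $\gamma(0)$ are parametrized by their restrictions
$y\in T^*\Sigma$. Following the flow for a time close to $L$ gives a symplectic
return map $\cP$, with a fixed point $y_0$ corresponding to $\gamma$. This map
is defined for all nearby metrics as well. A nonzero tangent vector $\zeta_0$
at $y_0$ determines a nontrivial Jacobi field $\zeta(t)$. The $m$-th iterate of
$\gamma$ is \emph{nondegenerate} if $(D\cP)^m$ has no nonzero fixed vector.

\begin{lem}\label{lem:variation}
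Let $H_\epsilon$ be a smooth family of geodesic Hamiltonians, and let
$K=\partial_\epsilon H_\epsilon$. All $\epsilon$-derivatives are taken at
$\epsilon=0$.
\begin{enumerate}
\item If $\gamma$ persists as a smooth family of closed geodesics, then
$\partial_\epsilon L=-\int_0^LK\,dt$.
\end{enumerate}
Assume further that $H_\epsilon=H_0$ over a neighbourhood of the base point of
$\gamma(0)$.
\begin{enumerate}
\setcounter{enumi}{1}
\item If $K$ vanishes along $\gamma$ and $D\cP\zeta_0=\zeta_0$, then
\[
\omega(\partial_\epsilon\cP(y_0),\zeta_0)=\pm\int_0^LdK(\zeta)\,dt.
\]
\item If $H_\epsilon-H_0$ and its differential vanish along $\gamma$, and
$(D\cP)^m\zeta_0=\zeta_0$, then
\[
\omega(\partial_\epsilon(D\cP)^m\zeta_0,\zeta_0)
=\pm\int_0^{mL}d^2K(\zeta,\zeta)\,dt.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The first statement is the first variation of length. For the second, let
$\chi(t)$ be the variation of the orbit with fixed initial point. For the
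third, let $\chi(t)$ be the variation of the Jacobi field with fixed initial
value. Then $\chi$ solves the linearized equation with an inhomogeneous term
that is $\omega$-dual to $dK$, respectively to $d^2K(\zeta,\cdot)$. Hence
$\frac{d}{dt}\omega(\chi,\zeta)$ is the stated integrand, up to a fixed sign.
By conservation of energy, $\chi$ is tangent to the energy level at the final
time. Adjusting the return time therefore does not change $\omega(\chi,\zeta)$.
\end{proof}

\subsection{Projective duality and its quantization}

Let $V$ be a Euclidean space of dimension at least three. Give $\PP(V)$ a round
metric, with Laplacian $\Delta_0=\dv\grad$. A covector on $\PP(V)$ is a pair
$(x,p)$ with $|x|=1$ and $\ip xp=0$, taken up to a common sign. An operator $A$
on $V$ generates a vector field $Y_A$ on $\PP(V)$, and
$h_{Y_A}(x,p)=\ip{Ax}{p}$. Thus the momentum map of $GL(V)$ sends $(x,p)$ to
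the nilpotent operator $T=\ip{\cdot}{p}x$.

If we identify a hyperplane with its normal line, the duality of \cite{Fa}
becomes
\[
\Phi(x,p)=\big(p/|p|,\,-|p|x\big),\qquad p\neq0.
\]
This is the time $\pi/2$ map of the Hamiltonian $|p|$. It is a homogeneous
symplectomorphism of the complement of the zero section, and it commutes with
$p\mapsto-p$.

Let $E_l\subset L^2(\PP(V))$ be the space of spherical harmonics of degree
$2l$. Let $U$ be the unitary involution that equals $(-1)^l$ on $E_l$.

\begin{lem}\label{lem:duality}
Let $R$ be a Killing field on $\PP(V)$. Let $f$ be the function on $\PP(V)$
given by a quadratic form, and let $P=\grad f$. Then
\begin{enumerate}
\item $h_R\circ\Phi=h_R$ and $h_P\circ\Phi=-h_P$;
\item $U$ commutes with $R$, and anticommutes with $P+\frac12\dv P$.
\end{enumerate}
\end{lem}

\begin{proof}
The field $R$ is $Y_A$ for a skew-symmetric $A$, and $P$ is $Y_A$ for a
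symmetric $A$. The first statement follows from
$h_{Y_A}(\Phi(x,p))=-\ip{Ap}{x}$.

A Killing field preserves each $E_l$. Multiplication by $f$ maps $E_l$ into
$E_{l-1}\oplus E_l\oplus E_{l+1}$. Since $\Delta_0$ is scalar on $E_l$, the
commutator
\[
\tfrac12[\Delta_0,f]=P+\tfrac12\dv P
\]
maps $E_l$ into $E_{l-1}\oplus E_{l+1}$. This proves the second statement.
\end{proof}

\section{A pair of dual metrics}

\subsection{Definitions and basic properties}

Unit quaternions identify $\PP(\R^4)$ with $SO(3)$, and the entries of a matrix
$q\in SO(3)$ become quadratic forms. For $x\in\R^3$, let $\hat x$ be the matrix
of $y\mapsto x\times y$, and let $R_x$ be the vector field $q\mapsto q\hat x$.
We use the same notation when $x$ depends on $q$. Put $R_j=R_{e_j}$. The metric
in which $R_1,R_2,R_3$ are orthonormal is round, and these three fields are
Killing. Thus $\Delta_0=\sum R_j^2$.

Fix $d\geq3$ and let $B=\R^d/\Z^d$. We regard $\R^3$ as the span of the first
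three coordinate vectors of $\R^d$, and write $\bar v$ for the projection of
$v\in\R^d$ to $\R^3$. For $1\leq i\leq d$ define
\[
w_i=q^{-1}\bar e_i,\qquad f_i=\ip{w_i}{e_1},\qquad P_i=\grad f_i,\qquad
A_i=f_iI-e_1w_i^{\mathsf T}.
\]
All four vanish for $i>3$. The vectors $w_1,w_2,w_3$ form an orthonormal basis.

\begin{lem}\label{lem:brackets}
We have $P_i=R_{e_1\times w_i}$, $\dv P_i=-2f_i$ and $R_1f_i=0$. Moreover,
\begin{equation}\label{eq:sums}
\sum_if_i^2=1,\qquad\sum_iP_if_i=2,
\end{equation}
and for constant $x,y\in\R^3$,
\[
[R_x,R_y]=R_{x\times y},\qquad[P_i,R_x]=R_{A_ix},\qquad
[P_i,P_j]=R_{w_i\times w_j}.
\]
In particular, $[P_i,R_1]=0$.
\end{lem}

\begin{proof}
From $R_xw_i=-x\times w_i$ we get $R_xf_i=\ip{x}{e_1\times w_i}$ and
$\Delta_0w_i=-2w_i$. This gives the first three formulas. It also gives
\eqref{eq:sums}, since $P_if_i=1-f_i^2$ for $i\leq3$.

The first bracket is the Lie bracket of $\mathfrak{so}(3)$. Put
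$y_i=e_1\times w_i$. Then $[P_i,R_x]=R_z$, where
\[
z=y_i\times x+e_1\times(x\times w_i)=f_ix-\ip{w_i}{x}e_1=A_ix.
\]
Finally, $P_iy_j=-e_1\times(y_i\times w_j)=-f_jy_i$. So $[P_i,P_j]=R_z$, where,
with $m=w_i\times w_j$,
\[
z=A_iy_j-f_jy_i=\ip{e_1}{m}e_1+e_1\times(m\times e_1)=m.\qedhere
\]
\end{proof}

Fix once and for all $a\in\R^d$ such that
\begin{equation}\label{eq:a}
\ip ak\notin2\pi\Z\qquad\text{for all }k\in\Z^d\setminus\{0\}.
\end{equation}
Let $\cS$ be the manifold of positive definite symmetric $3\times3$ matrices of
determinant one.

\begin{defn}
On $M=B\times SO(3)$ consider the vector fields
\[
X_i^\pm=\partial_i+a_iR_1\pm P_i,\qquad1\leq i\leq d.
\]
For a smooth map $c:B\to\cS$, the \emph{dual metrics} $g_+$ and $g_-$ are
defined by
\[
g_\pm^{-1}=\sum_iX_i^\pm\otimes X_i^\pm+C,\qquad
C=\sum_{j,k}c_{jk}(b)\,R_j\otimes R_k.
\]
\end{defn}

Both metrics make $M\to B$ a Riemannian submersion onto the flat torus. Their
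horizontal distributions come from two mutually dual connections on the trivial
bundle $B\times\R^4$. The frame $(X_i^\pm,R_j)$ differs from $(\partial_i,R_j)$
by a unipotent matrix, and $\det c=1$. Hence both metrics have the same volume
form, namely the product one.

For a covector $\xi$ we put $r_j=\xi(R_j)$, and call $\xi$ \emph{horizontal} if
$r=0$. We also put
\[
\nabla_ic=\partial_ic+a_i(\hat e_1c-c\hat e_1),\qquad
|S|^2=\tr(c^{-1}Sc^{-1}S).
\]
By Lemma \ref{lem:brackets}, the tensor $\Lie_{X_i^\pm}C$ is vertical, and its
matrix in the frame $R_j$ is
\begin{equation}\label{eq:LieC}
\nabla_ic\pm(A_ic+cA_i^{\mathsf T}).
\end{equation}

\begin{lem}\label{lem:horizontal}
The horizontal covectors form an invariant set for the geodesic flow of
$g_\pm$. This set contains no closed geodesic.
\end{lem}

\begin{proof}
The brackets of the frame fields are all vertical. By \eqref{eq:momentum}, the
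set $r=0$ is therefore invariant, and the functions $v_i=\xi(X_i^\pm)$ are
constant along its orbits. So a horizontal geodesic is an integral curve of
$\sum v_iX_i^\pm$, with $v$ a constant unit vector.

Along this curve the function $f=\sum v_if_i$ has derivative $\pm|\grad f|^2$,
because $R_1f=0$. If the curve is closed, of length $L$, then $\grad f$
vanishes along it. Hence $q(t)=q(0)\exp(t\ip av\hat e_1)$. The closing
conditions are now $Lv\in\Z^d$ and $\ip{a}{Lv}\in2\pi\Z$, which contradict
\eqref{eq:a}.
\end{proof}

\begin{defn}
Let $\cC$ be the set of smooth maps $c:B\to\cS$ such that no $c(b)$ has an
eigenvector orthogonal to $e_1$.
\end{defn}

Through the matrix logarithm, $\cC$ is a nonempty open subset of a separable
Fr\'echet space. It is therefore a Baire space. We say that a property holds
for \emph{generic} $c$ if it holds on a residual subset of $\cC$. Note that for
$c\in\cC$, the vector $e_1$ is never an eigenvector of $c(b)$.

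\begin{rem}\label{rem:rank}
The tangent space $T_c\cS$ consists of the symmetric matrices $S$ with
$\tr(c^{-1}S)=0$. A symmetric matrix that is trace-orthogonal to $T_c\cS$ is a
multiple of $c^{-1}$. If its rank is at most two, it is therefore zero. In
particular, for every $r\neq0$ there is $S\in T_c\cS$ with $\ip{Sr}{r}>0$.
\end{rem}

\subsection{Main theorems}

Let $\Phi$ and $U$ act on $T^*M$ and $L^2(M)$ through the factor $SO(3)$.

\begin{thm}\label{thm:isospectral}
For every smooth $c:B\to\cS$, the Laplacians $\Delta_\pm$ of $g_\pm$ satisfy
$U\Delta_+=\Delta_-U$. In particular, $g_+$ and $g_-$ are isospectral.
\end{thm}

\begin{proof}
The volume form is the product one, and the $R_j$ are divergence free. Hence
\[
\Delta_\pm=\sum_i(X_i^\pm+\dv X_i^\pm)X_i^\pm+\sum_{j,k}c_{jk}R_jR_k,
\qquad\dv X_i^\pm=\mp2f_i.
\]
Introduce the operators
\[
Z_i^\pm=X_i^\pm\mp f_i=\partial_i+a_iR_1\pm\big(P_i+\tfrac12\dv P_i\big).
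\]
The $i$-th term of the first sum is
\[
(Z_i^\pm\mp f_i)(Z_i^\pm\pm f_i)=(Z_i^\pm)^2+P_if_i-f_i^2,
\]
where $P_if_i$ is the derivative of $f_i$ along $P_i$. By \eqref{eq:sums}, the
potential adds up to a constant:
\[
\Delta_\pm=\sum_i(Z_i^\pm)^2+\sum_{j,k}c_{jk}R_jR_k+1.
\]
The operator $U$ commutes with $\Delta_0$, with $\partial_i$ and with functions
of $b$. In particular, it preserves $C^\infty(M)$. By Lemma \ref{lem:duality},
$UR_j=R_jU$ and $UZ_i^+=Z_i^-U$. The theorem follows.
\end{proof}

\begin{thm}\label{thm:conjugate}
For every smooth $c:B\to\cS$, the map $\Phi$ conjugates the geodesic flows of
$g_+$ and $g_-$ on the set $r\neq0$. It induces a bijection between their
closed geodesics. This bijection commutes with iteration and with reversal of
orientation, and preserves lengths and conjugacy classes of linearized return
maps.
\end{thm}

\begin{proof}
By Lemma \ref{lem:duality}, $\Phi$ preserves $b$ and $r$, and
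$h_{X_i^-}\circ\Phi=h_{X_i^+}$. Thus it is a symplectomorphism of $\{r\neq0\}$
that pulls one Hamiltonian back to the other. It commutes with
$\xi\mapsto-\xi$. By Lemma \ref{lem:horizontal}, every closed geodesic lies in
its domain.
\end{proof}

\begin{thm}\label{thm:different}
The set of $c\in\cC$ for which $\min\scal(g_+)\neq\min\scal(g_-)$ is open and
nonempty.
\end{thm}

\begin{proof}
Openness is clear. In Appendix \ref{sub:scalar} we show that
\begin{equation}\label{eq:scal}
\scal(g_\pm)(b,q)=\sigma(c(b))-\frac14\sum_i|\nabla_ic|^2\pm\tr(qN(b)).
\end{equation}
Here $\sigma$ is a smooth function on $\cS$, and $N$ is the $3\times3$ matrix
with columns $(\nabla_ic)c^{-1}e_1$, $i\leq3$. In terms of $h=c^{-1}e_1$, these
columns are
\[
-c\,(\partial_ih+a_i\,e_1\times h).
\]

The map $c\mapsto h$ is a submersion from $\cS$ to $\R^3$. Indeed, its
differential is $S\mapsto-c^{-1}Sh$. Every vector has the form $Sh$ with $S$
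symmetric, and $S$ can be moved into $T_c\cS$ by adding a multiple of
$xx^{\mathsf T}$ with $0\neq x\perp h$. So there are local coordinates
$(h,k)\in\R^3\times\R^2$ on $\cS$.

Fix $b_0\in B$. By a $C^0$-small modification of a constant map, we can find
$c^0\in\cC$ with $N(b_0)=I$. Let $\chi:\R^d\to\R^2$ be smooth, nonzero and
supported in the unit ball. Define $c^\epsilon$ by keeping $h$, and adding
$\epsilon\chi((b-b_0)/\epsilon^2)$ to $k$.

As $\epsilon\to0$, both $c^\epsilon$ and its matrix $N$ converge uniformly,
while the maximum of $\sum|\nabla_ic^\epsilon|^2$ tends to infinity. Nothing
changes outside the $\epsilon^2$-ball around $b_0$. Hence, for small
$\epsilon$, we have $c^\epsilon\in\cC$, and both minima are attained over this
ball. There $N=I+o(1)$. The trace of a rotation ranges over $[-1,3]$, so
\[
\min\scal(g_+)-\min\scal(g_-)\longrightarrow-1-(-3)=2.\qedhere
\]
\end{proof}

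\section{The closed geodesics}

By Theorem \ref{thm:conjugate}, it is enough to study $g_+$. We drop the sign
from the notation.

\subsection{Background}

\subsubsection{The geodesic equations}

We use $(b,q,v,r)$ as coordinates on $T^*M$, where $v_i=\xi(X_i)$. Then
$2H=|v|^2+\ip{cr}{r}$. Put $w=q^{-1}\bar v$, and
\[
J_rx=e_1\times(r\times x)=x_1r-r_1x,\qquad\Theta=\ip{cr}{r}e_1-r_1cr.
\]
From \eqref{eq:momentum}, \eqref{eq:LieC} and Lemma \ref{lem:brackets} we
obtain
\begin{equation}\label{eq:flow}
\dot b=v,\qquad\dot v=F,\qquad\dot q=q\hat\Omega,\qquad\dot r=G,
\end{equation}
where
\begin{align*}
F&=(qr)\times\bar v-q\Theta-\tfrac12\big(\ip{(\nabla_ic)r}{r}\big)_{i=1}^d,\\
\Omega&=cr+\ip av\,e_1+e_1\times w,\\
G&=r\times\big(cr+\ip av\,e_1\big)+J_rw.
\end{align*}
For instance, $\dot v_j=\sum_iv_i\,\xi([X_i,X_j])-\frac12(\Lie_{X_j}C)(r,r)$,
and $\ip{A_jcr}{r}=\ip{w_j}{\Theta}$. We will use the following elementary
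fact:
\begin{equation}\label{eq:plane}
\text{if $r\neq0$ and $J_r$ vanishes on a plane, then $r_1=0$ and the plane is
$e_1^\perp$.}
\end{equation}

\subsubsection{The reduced equations}

Where $v\neq0$, we may parametrize a geodesic by the arc length $s$ of the
curve $b$. A prime will denote $d/ds$. Put $u=v/|v|$ and $\rho=r/|v|$. In the
variables $(v,r)$, the functions $F$ and $G$ are homogeneous quadratic, and
$\Omega$ is linear. So \eqref{eq:flow} becomes
\begin{equation}\label{eq:reduced}
b'=u,\qquad u'=F-\ip Fu\,u,\qquad q'=q\hat\Omega,\qquad
\rho'=G-\ip Fu\,\rho,
\end{equation}
with $F,G,\Omega$ now evaluated at $(u,q,\rho)$. The speed of $b$ is recovered
from
\begin{equation}\label{eq:speed}
|v|=(1+\ip{c\rho}{\rho})^{-1/2},\qquad(\log|v|)'=\ip Fu.
\end{equation}

Let $\phi$ be an expression involving $c(b)$ and its first derivatives
$Dc(b)$. For $\nu\in\R^d$ and $S\in T_{c(b)}\cS$, we write
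$\partial_{\nu,S}\phi$ for the derivative of $\phi$ when each $\partial_ic$ is
varied by $\nu_iS$, all other arguments being fixed. Thus
\begin{equation}\label{eq:force}
\partial_{\nu,S}F=-\tfrac12\ip{S\rho}{\rho}\,\nu,\qquad
\partial_{\nu,S}G=0,\qquad\partial_{\nu,S}\Omega=0.
\end{equation}
For $\nu\perp u$, such a variation steers the curve $b$, and has no direct
effect on $q'$ and $\rho'$.

\subsection{The projection to the torus}

We first exclude geodesics that stay in one fibre.

\begin{lem}\label{lem:vertical}
For generic $c$, no geodesic has $v=0$ on an interval.
\end{lem}

\begin{proof}
On such an interval $b$ is constant, $F=0$, and
\begin{equation}\label{eq:euler}
\dot r=r\times cr,\qquad\dot q=q\,\widehat{cr}.
\end{equation}
Here $|r|$ is a nonzero constant. After rescaling time we may assume $|r|=1$.

Suppose first that $cr=\lambda r$, so that $r$ is constant. Then
$\Theta=\lambda(e_1-r_1r)$ is orthogonal to $r$. It is nonzero, since $e_1$ is
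not an eigenvector of $c(b)$. Hence $q\Theta$ is not constant, while the last
term of $F$ is constant. This contradicts $F=0$.

Otherwise $\dot r$ never vanishes. Shift time so that the interval contains
$0$. Choose rational times $t_1,t_2,t_3$ in it, so close together that the
vectors $z_k=r(t_k)$ are pairwise non-parallel and $\ip{cz_1}{z_2}\neq0$.

We claim that the functionals $S\mapsto\ip{Sz_k}{z_k}$ on $T_c\cS$ are
independent. A relation between them means that
$\sum\alpha_kz_kz_k^{\mathsf T}=\lambda c^{-1}$. If $\lambda\neq0$, then the
$z_k$ form a $c$-orthogonal basis, which is false. So $\lambda=0$. The matrices
$z_kz_k^{\mathsf T}$ are independent because the $z_k$ are pairwise
non-parallel, and the claim follows.

For $y\in Y=B\times SO(3)\times S^2$, solve \eqref{eq:euler} with initial value
$y$. Let $\Psi(y,c)\in\R^{3d}$ be the values of $F$, with $v=0$, at the times
$t_1,t_2,t_3$. Our geodesic gives a zero of $\Psi$. Equations \eqref{eq:euler}
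do not involve $Dc(b)$, so by the claim, varying $Dc(b)$ shows that $D\Psi$ is
onto at this zero. But $3d>d+5=\dim Y$. By Lemma \ref{lem:sard}, a generic $c$
has no such zero, for any of the countably many choices of the $t_k$.
\end{proof}

The next lemma says that a relation which can be broken by steering does not
hold on an interval.

\begin{lem}\label{lem:steer}
Let $Y$ be a manifold, with smooth maps $b:Y\to B$ and $u:Y\to S^{d-1}$.
Consider a differential equation $y'=W(y,c(b),Dc(b))$ with smooth right-hand
side, along which $b'=u$. Let $\phi(y,c(b),Dc(b))$ be a smooth function with
values in a Euclidean space. Then the following holds for generic $c$. If
$\phi$ vanishes on an interval of a solution, then on that interval
$\partial_{\nu,S}\phi=0$ for all $\nu\perp u$ and all $S\in T_{c(b)}\cS$.
\end{lem}

\begin{proof}
We may assume that $\phi$ is scalar. Let $m=\dim Y+1$. For rational
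$0<s_1<\dots<s_m$, let $\Psi(y,c)\in\R^m$ be the values of $\phi$ at the times
$s_k$ on the solution that starts at $y$. By Lemma \ref{lem:sard}, for generic
$c$ none of these countably many maps has a zero $(y,c)$ at which $D\Psi$ is
onto.

Suppose that the conclusion fails for such a $c$. After shrinking and shifting
the interval, we may assume that it is $[0,s_*]$, that $b$ is an embedding on
it, and that at each of its points $\partial_{\nu,S}\phi\neq0$ for some
$\nu\perp u$ and some $S$. Choose the $s_k$ in $(0,s_*)$, so that $\Psi=0$.

Fix $k$, and take such $\nu$ and $S$ at the time $s_k$. Extend $S$ to a smooth
field $S(b)\in T_{c(b)}\cS$. As $\nu\perp u$, there is a function $n$ near
$b(s_k)$ that vanishes on the arc and has gradient $\nu$ at $b(s_k)$. Let
$\chi$ be a compactly supported function with $\chi(0)=1$, and vary $c$ by
\[
\delta c=\chi\big((b-b(s_k))/\epsilon\big)\,n(b)\,S(b).
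\]
Along the arc $\delta c$ vanishes. Its derivative $D\delta c$ is bounded there
uniformly in $\epsilon$, and is supported in a time interval of length
$O(\epsilon)$. Hence the variation of the solution is $O(\epsilon)$. The
variation of $\Psi$ is therefore $\partial_{\nu,S}\phi$ times the $k$-th
coordinate vector, plus $O(\epsilon)$. This holds for each $k$, so $D\Psi$ is
onto, a contradiction.
\end{proof}

We will apply the lemma to two extensions of \eqref{eq:reduced}, on the set
$\rho\neq0$.
\begin{itemize}
\item The \emph{doubled system} has additional unknowns
$(\tilde q,\tilde\rho)$. They obey the last two equations of
\eqref{eq:reduced}, with the same $b$ and $u$.
\item The \emph{linearized system} has additional unknowns
$\delta q=q\hat\theta$ and $\delta\rho$. They obey the linearization in
$(q,\rho)$ of the last two equations of \eqref{eq:reduced}, with $b$ and $u$
not varied.
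\end{itemize}
In both cases we write $x$ for the collection of all unknowns other than $b$
and $u$. By \eqref{eq:force}, $\partial_{\nu,S}(x')=0$ whenever $\nu\perp u$.

\begin{cor}\label{cor:affine}
Consider either system. Let $\ell\in\R^d$ and $\kappa\in\R$ be given smooth
functions of $x$ and $c(b)$. For generic $c$, if $\ip{\ell}{u}=\kappa$ on an
interval of a solution, then $\ell=0$ on that interval.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:steer} to $\phi=(\ip\ell u-\kappa)'$, expressed by means
of the differential equation. For $\nu\perp u$, neither $x'$ nor $(c(b))'$ is
affected by $\partial_{\nu,S}$. So by \eqref{eq:force},
\[
\partial_{\nu,S}\phi=-\tfrac12\ip{S\rho}{\rho}\ip{\ell}{\nu}.
\]
By Remark \ref{rem:rank}, $\ell$ is parallel to $u$ on the interval.

Thus the functions $\ell_iu_j-\ell_ju_i$ vanish there. They are again linear in
$u$, so by the same argument their coefficient vectors are parallel to $u$.
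These vectors are also orthogonal to $u$, hence zero. Therefore $\ell=0$.
\end{proof}

\begin{prop}\label{prop:observe}
For generic $c$ the following hold.
\begin{enumerate}
\item Suppose that two non-horizontal geodesic arcs, along which $v\neq0$,
project onto the same embedded arc of $B$. Then they coincide up to
orientation.
\item Let $\zeta$ be a Jacobi field along a non-horizontal geodesic. Suppose
that on some interval $v\neq0$ and the $b$-component of $\zeta$ is parallel to
$v$. Then $\zeta$ is trivial.
\end{enumerate}
\end{prop}

\begin{proof}
We take $c$ generic for the finitely many applications of Lemma
\ref{lem:steer} and Corollary \ref{cor:affine} made below.

(1) Orient the arcs in the same way, and parametrize them by $s$. Then they
have the same $b$ and $u$, and together they solve the doubled system. We mark
the quantities of the second arc by a tilde.

Since $u'$ is the same for both arcs, the component of $F-\tilde F$ orthogonal
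to $u$ vanishes. By Lemma \ref{lem:steer} and \eqref{eq:force}, we get
$\ip{S\rho}{\rho}=\ip{S\tilde\rho}{\tilde\rho}$ for all $S\in T_c\cS$. By
Remark \ref{rem:rank}, $\rho\rho^{\mathsf T}=\tilde\rho\tilde\rho^{\mathsf T}$.
So $\tilde\rho=\varepsilon\rho$ for a constant sign $\varepsilon$.

Now \eqref{eq:speed} gives $\ip{\tilde F}{u}=\ip Fu$. Hence $\tilde F=F$, and
$\tilde G=\varepsilon G$ by \eqref{eq:reduced}. Written out, these two
equations are
\begin{align*}
(q\rho-\varepsilon\tilde q\rho)\times\bar u&=(q-\tilde q)\Theta,\\
J_\rho(q^{-1}-\tilde q^{-1})\bar u&=(\varepsilon-1)\,\rho\times c\rho.
\end{align*}
They are affine in $u$, with coefficients that depend only on $x$ and $c(b)$.
By Corollary \ref{cor:affine} their linear parts vanish, and then so do their
constant terms. Therefore
\begin{equation}\label{eq:three}
q\rho=\varepsilon\tilde q\rho,\qquad J_\rho(q^{-1}-\tilde q^{-1})=0,\qquad
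(\varepsilon-1)\,\rho\times c\rho=0.
\end{equation}

Suppose that $q\neq\tilde q$ at some time, and consider the rotation
$k=\tilde q^{-1}q$. The image of $q^{-1}-\tilde q^{-1}=(I-k)q^{-1}$ is the
plane orthogonal to the axis of $k$. By \eqref{eq:three} and \eqref{eq:plane},
this axis is $e_1$, and $\rho\perp e_1$. Since $k\rho=\varepsilon\rho$ and
$k\neq I$, we must have $\varepsilon=-1$. The last equation in
\eqref{eq:three} now says that $\rho$ is an eigenvector of $c$ orthogonal to
$e_1$. This is impossible for $c\in\cC$. Hence $q=\tilde q$, and then
$\varepsilon=1$ by the first equation in \eqref{eq:three}.

(2) After adding a variable multiple of the Hamiltonian vector field, $\zeta$
becomes a solution $(\delta b,\delta u,\delta q,\delta\rho)$ of the
linearization of \eqref{eq:reduced}. By assumption $\delta b=\psi u$ for some
function $\psi$. As $(\delta b)'=\delta u$ is orthogonal to $u$, the function
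$\psi$ is constant. Subtracting $\psi$ times the vector field
\eqref{eq:reduced}, we get $\delta b=0$ and $\delta u=0$. We thus have a
solution of the linearized system, on which the component of $\delta F$
orthogonal to $u$ vanishes.

We have $\partial_{\nu,S}\,\delta F=-\ip{S\rho}{\delta\rho}\nu$. By Lemma
\ref{lem:steer} and Remark \ref{rem:rank}, it follows that
$\rho\,\delta\rho^{\mathsf T}+\delta\rho\,\rho^{\mathsf T}=0$. So
$\delta\rho=0$. As before, \eqref{eq:speed} and \eqref{eq:reduced} now give
$\delta F=0$ and $\delta G=0$, that is,
\[
\big(q(\theta\times\rho)\big)\times\bar u=q(\theta\times\Theta),\qquad
J_\rho(\theta\times q^{-1}\bar u)=0.
\]
By Corollary \ref{cor:affine}, $\theta\times\rho=0$, and $J_\rho$ vanishes on
the image of $\hat\theta$. If $\theta\neq0$, then \eqref{eq:plane} gives
$\theta\parallel e_1$ and $\rho\perp e_1$. This contradicts
$\theta\times\rho=0$. Hence $\theta=0$. So $\zeta$ is a multiple of the
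Hamiltonian vector field on the interval, and therefore everywhere.
\end{proof}

We call $c\in\cC$ \emph{regular} if it satisfies the conclusions of Lemma
\ref{lem:vertical} and Proposition \ref{prop:observe}. A generic $c$ is
regular. Recall that, by Lemma \ref{lem:horizontal}, $r$ never vanishes on a
closed geodesic.

\begin{cor}\label{cor:window}
Let $c$ be regular, and let $\gamma_1,\dots,\gamma_k$ be distinct primitive
unoriented closed geodesics. Then every time interval of $\gamma_1$ contains an
open interval $I$ with the following properties. On $I$ we have $v\neq0$, and
$b$ is an embedding. There is an open set $O\subset B$ containing $b(I)$ which
the projections of $\gamma_1,\dots,\gamma_k$ visit only at the times in $I$.
\end{cor}

\begin{proof}
View $b$ as a map on the disjoint union of the $k$ parameter circles. By Lemma
\ref{lem:vertical}, the given interval contains an open interval $I_1$ on whose
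closure $v\neq0$ and $b$ is an embedding. Let $I_0\subset I_1$ be a compact
interval, and let $Q$ be the complement of $I_1$ in the union of the circles.
It is enough to find $t\in I_0$ with $b(t)\notin b(Q)$, since a small ball
around $b(t)$ will then serve as $O$.

The set $b(Q)$ is covered by countably many compact sets. One of them is the
image of $Q\cap\{v=0\}$, which has zero length. The others are images of
compact intervals, disjoint from $I_0$, on which $v\neq0$ and $b$ is an
embedding. If $b(I_0)\subset b(Q)$, then by Baire's theorem one of these sets
contains a subarc of $b(I_0)$. It cannot be the first one.

By Proposition \ref{prop:observe}(1), the covector $\gamma_1(t)$, for some
$t\in I_0$, then agrees up to sign with the covector at another time. This is
impossible, because the $\gamma_j$ are distinct and primitive, and a geodesic
cannot retrace itself backwards.
\end{proof}

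\subsection{Main theorems}\label{sub:bumpy}

The triples consisting of $c\in\cC$, a periodic unit covector and a period form
a separable metric space. Hence countably many local return maps $\cP_c(y)$,
each defined on an open set of pairs $(y,c)$, account for all closed geodesics
of all the metrics in our family. A variation $\delta c$ changes the
Hamiltonian by
\[
K=\tfrac12\ip{\delta c\,r}{r}.
\]

\begin{prop}\label{prop:primitive}
For generic $c$, every primitive closed geodesic is nondegenerate.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:sard} to the countably many maps
$\Psi(y,c)=\cP_c(y)-y$. It is enough to show that $D\Psi$ is onto at
$(y_0,c)$ when $c$ is regular and $y_0$ represents a primitive closed geodesic
$\gamma$. Since $D\cP$ is symplectic, the image of $D\cP-I$ is the
$\omega$-orthogonal complement of its kernel. So, for each nonzero fixed vector
$\zeta_0$, we need a variation for which the integral in Lemma
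\ref{lem:variation}(2) is nonzero.

Take $I$ and $O$ from Corollary \ref{cor:window}, with $0\notin I$. Let
$\delta b$ be the $b$-component of the Jacobi field $\zeta$. By Proposition
\ref{prop:observe}(2), there is a time in $I$ at which $\delta b$ is not
parallel to $v$. Near the corresponding point of $B$, choose a smooth field
$S(b)\in T_{c(b)}\cS$ with $\ip{Sr}{r}>0$ along the arc. Choose also a function
$n$, supported in a small compact subset of $O$ and vanishing on the arc, such
that $dn(\delta b)$ is nonnegative and not identically zero. For
$\delta c=nS$ we get
\[
\int_0^LdK(\zeta)\,dt=\frac12\int_Idn(\delta b)\ip{Sr}{r}\,dt>0.\qedhere
\]
\end{proof}

By the implicit function theorem, a nondegenerate primitive closed geodesic
extends to a \emph{branch} $c\mapsto\gamma_c$ of such geodesics, defined on an
open subset of $\cC$. Countably many branches account for all nondegenerate
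primitive closed geodesics.

\begin{thm}\label{thm:bumpy}
For generic $c$, the metrics $g_+$ and $g_-$ are bumpy.
\end{thm}

\begin{proof}
Fix a branch and an integer $m\geq2$. The set of $c$ for which the $m$-th
iterate of $\gamma_c$ is degenerate is closed in the domain of the branch. In
view of Proposition \ref{prop:primitive} and Theorem \ref{thm:conjugate}, it is
enough to show that this set has no interior. If it had, its interior would
contain a regular $c$.

For this $c$ take $I$, $O$ and $S$ as in the previous proof. This time let
$n\geq0$ be a function with small compact support in $O$ that vanishes on the
arc, and whose Hessian is positive definite in the normal directions along some
subarc. Let $c_\epsilon(b)$ be the image of $\epsilon\,n(b)S(b)$ under the
exponential map of $\cS$ at $c(b)$. Then $c_\epsilon$ agrees with $c$ to first
order along the projection of $\gamma_c$, so $\gamma_c$ remains a geodesic.

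Let $\mathcal R_\epsilon$ be the $m$-th power of its linearized return map. For
a nonzero fixed vector $\zeta_0$ of $\mathcal R_0$, the function
\[
d^2K(\zeta,\zeta)=\tfrac12\,d^2n(\delta b,\delta b)\ip{Sr}{r}
\]
is nonnegative. By Proposition \ref{prop:observe}(2) it is not identically
zero. So Lemma \ref{lem:variation}(3) gives
\begin{equation}\label{eq:crossing}
\omega(\partial_\epsilon\mathcal R_\epsilon\,\zeta_0,\zeta_0)\neq0.
\end{equation}

On the other hand, $\mathcal R_\epsilon$ has a unit fixed vector
$\zeta_\epsilon$ for all small $\epsilon$. Along a sequence $\epsilon\to0$,
these vectors converge to a unit fixed vector $\zeta_0$ of $\mathcal R_0$.
Since $\mathcal R_0$ is symplectic,
\[
\omega\big((\mathcal R_\epsilon-\mathcal R_0)\zeta_\epsilon,\zeta_0\big)
=\omega(\zeta_\epsilon,\zeta_0)
-\omega(\mathcal R_0\zeta_\epsilon,\mathcal R_0\zeta_0)=0.
\]
Dividing by $\epsilon$ and passing to the limit contradicts
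\eqref{eq:crossing}.
\end{proof}

\begin{thm}\label{thm:simple}
For generic $c$, and for each of the metrics $g_\pm$, the lengths of the
primitive unoriented closed geodesics are linearly independent over $\Q$.
\end{thm}

\begin{proof}
Fix finitely many branches, with lengths $L_1(c),\dots,L_k(c)$, and nonzero
integers $m_1,\dots,m_k$. Consider the open set of $c$ on which these branches
are defined and give distinct unoriented geodesics. It is enough to show that
the closed subset where $\sum m_jL_j=0$ has no interior.

Otherwise its interior would contain a regular $c$. Take $I$ and $O$ from
Corollary \ref{cor:window}. By Remark \ref{rem:rank}, there is a variation
$\delta c$, supported in $O$, for which $\ip{\delta c\,r}{r}$ is nonnegative
and not identically zero on $I$. By Lemma \ref{lem:variation}(1),
\[
\delta\sum_jm_jL_j=-\frac{m_1}{2}\int_I\ip{\delta c\,r}{r}\,dt\neq0,
\]
a contradiction. There are only countably many choices of branches and
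integers. Together with Proposition \ref{prop:primitive} this proves the
statement for $g_+$, and Theorem \ref{thm:conjugate} transfers it to $g_-$.
\end{proof}

\begin{cor}
For every $d\geq3$ there is $c\in\cC$ for which the metrics $g_\pm$ on
$T^d\times\R\PP^3$ have all three properties stated in the first theorem of the
introduction.
\end{cor}

\begin{proof}
The nonempty open set of Theorem \ref{thm:different} meets the residual set on
which Theorems \ref{thm:bumpy} and \ref{thm:simple} hold. For $c$ in the
intersection, the metrics are isospectral by Theorem \ref{thm:isospectral}.
\end{proof}

\appendix

\section{Appendix}

\subsection{A parametric form of Sard's theorem}

The following standard argument is included because our parameter space is not
a Banach space.

\begin{lem}\label{lem:sard}
Let $Y$ be a finite-dimensional manifold, and let $\Psi$ be a map from an open
subset of $Y\times\cC$ to $\R^m$. Assume that $\Psi$ is smooth when $c$ is
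restricted to a finite-dimensional affine subspace, and that $\Psi$ and its
directional derivatives are continuous in $(y,c)$. Then, for generic $c$, the
partial differential $\partial_y\Psi$ is onto at every zero $(y,c)$ at which
the full differential $D\Psi$ is onto. In particular, if $m>\dim Y$, a generic
$c$ has no such zeros.
\end{lem}

\begin{proof}
Let $(y_0,c_0)$ be a zero at which $D\Psi$ is onto. There is a
finite-dimensional space $E$ of variations of $c$ such that the restriction of
$D\Psi$ to $TY\oplus E$ is onto on a neighbourhood $Y_0\times\cC_0$ of
$(y_0,c_0)$. Let $Q\subset Y_0$ be a compact neighbourhood of $y_0$. Let $Z$ be
the set of $c\in\cC_0$ for which $\Psi(\cdot,c)$ has a zero in $Q$ at which
$\partial_y\Psi$ is not onto. Then $Z$ is closed in $\cC_0$.

For any $c\in\cC_0$, the zeros of $\Psi$ in $Y_0\times((c+E)\cap\cC_0)$ form a
manifold. The set $Z\cap(c+E)$ consists of critical values of the projection of
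this manifold to $c+E$. By Sard's theorem it has measure zero in $c+E$. So $Z$
is nowhere dense. Countably many of the neighbourhoods $Q\times\cC_0$ cover all
the zeros at which $D\Psi$ is onto, and the lemma follows.
\end{proof}

The regularity assumptions hold for all the maps $\Psi$ used above, by the
smooth dependence of solutions of differential equations on parameters.

\subsection{The scalar curvature of the dual metrics}\label{sub:scalar}

We prove \eqref{eq:scal}. The fields $X_i=X_i^\pm$ are the horizontal lifts of
a parallel orthonormal frame of the flat base. O'Neill's formula
\cite[Corollary 9.37]{Be} therefore reads
\begin{align*}
\scal(g_\pm)={}&\scal_{\mathrm{fibre}}-\frac14\sum_{i,j}\big|[X_i,X_j]\big|^2
-\frac14\sum_i|\Lie_{X_i}C|^2\\
&-\sum_i\big((\dv X_i)^2+2X_i\dv X_i\big).
\end{align*}
The fibre metric is left-invariant, so the first term depends only on $c(b)$.
By Lemma \ref{lem:brackets} we have $[X_i,X_j]=R_{w_i\times w_j}$, so the
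second term is $-\frac12\tr c^{-1}$. The last sum equals
$\sum(4f_i^2-4P_if_i)=-4$.

It remains to expand the third term, using \eqref{eq:LieC}. For
$S=\nabla_ic$ we have $\tr(c^{-1}S)=0$. Hence
\[
\tr\big(c^{-1}Sc^{-1}(A_ic+cA_i^{\mathsf T})\big)=2\tr(Sc^{-1}A_i)
=-2\ip{w_i}{Sc^{-1}e_1}.
\]
Summing over $i$ gives
\[
\frac14\sum_i|\Lie_{X_i}C|^2=\frac14\sum_i|\nabla_ic|^2\mp\tr(qN)
+\frac14\sum_i|A_ic+cA_i^{\mathsf T}|^2.
\]
The matrix $A_i$ is linear in $w_i$. So the last sum is a fixed quadratic form
summed over the orthonormal basis $w_1,w_2,w_3$, and it depends only on $c(b)$.
Collecting in $\sigma$ all the terms that depend only on $c(b)$, we obtain
\eqref{eq:scal}.

\end{document}
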